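\documentclass[12pt]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\classb}{\mathcal{B}}
\newcommand{\hypdim}{\dim_{\mathrm{hyp}}}
\newcommand{\evhypdim}{\operatorname{edim}_{\mathrm{hyp}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\title[Connected Julia sets of dimension one]{Connected Julia sets of dimension one\\ and the hyperbolic dimension\\ of entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

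\begin{document}

\begin{abstract}
We construct a transcendental entire function whose Julia set is connected and has Hausdorff dimension one. Its hyperbolic dimension can be taken arbitrarily small.

More generally, we determine the possible values of the hyperbolic dimension $h$ of a transcendental entire function together with the Hausdorff dimension $H$ of its Julia set. The known restrictions $0<h\le H$ and $1\le H\le 2$ are the only ones, and each such pair occurs for a function with connected Julia set.
\end{abstract}

\maketitle

\section{Introduction}

This article compares two ways of measuring the Julia set $J(f)$ of an entire function $f$. One is the Hausdorff dimension $\dim J(f)$. The other sees only expanding dynamics. A compact forward-invariant set is \emph{hyperbolic} if some iterate of $f$ has derivative of modulus greater than one on it, and the \emph{hyperbolic dimension} is
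\[
 \hypdim(f)=\sup\{\dim K\colon K\text{ is a hyperbolic set of }f\}.
\]
This number equals the dimension of the radial Julia set \cite{Rem09}. It is the exponent at which one looks for natural conformal and invariant measures \cite{UZ03,MU08}.

For rational maps it is very difficult to separate the two dimensions; this was first achieved by Avila and Lyubich \cite{AL22}. For transcendental functions they frequently differ, already in the exponential family \cite{McM87,UZ03}. It is therefore natural to ask what relations between them remain. Every transcendental entire function satisfies
\begin{equation}\label{eq:restrictions}
 0<\hypdim(f)\le\dim J(f)\qquad\text{and}\qquad 1\le\dim J(f)\le 2.
\end{equation}
Positivity follows from the Ahlfors islands theorem \cite{Sta94}. The bound $\dim J(f)\ge1$ comes from Baker's result that $J(f)$ contains non-degenerate continua \cite{Bak75}.

\subsection*{Connected Julia sets}
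In many settings, connectivity forces both dimensions above one. For polynomials, Zdunik's theorem \cite{Zdu90} leaves only circles and segments as exceptions, and Gao and Xu \cite{GX26} recently obtained such a dichotomy for connected Julia sets of rational maps. In the \emph{Eremenko--Lyubich class} $\classb$ of transcendental entire functions with bounded singular set, $J(f)\cup\{\infty\}$ is always connected. Here Stallard \cite{Sta96} proved that $\dim J(f)>1$, and Bara\'nski, Karpi\'nska and Zdunik \cite{BKZ09} that $\hypdim(f)>1$.

Whether a transcendental Julia set can have dimension one at all was open from Baker's work until Bishop \cite{Bis18} found an example; see also \cite{BL21}. These examples rely on multiply connected wandering domains, which break the Julia set into uncountably many pieces. To our knowledge, it was not known whether dimension one is possible without such domains. We show that it is.

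\begin{thm}[A connected Julia set of dimension one]\label{thm:one}
There is a transcendental entire function $f$ such that $J(f)$ is connected and $\dim J(f)=1$. All Fatou components of $f$ are bounded and simply connected, and $\hypdim(f)$ may be taken arbitrarily small.
\end{thm}

The proof is independent of \cite{Bis18}, so it also gives a new and short solution of the original problem. It does not recover the finer properties of Bishop's example, which has packing dimension one. By \cite{Ber12b}, our Julia sets have packing dimension two.

\subsection*{The range of the two dimensions}
Several parts of the region \eqref{eq:restrictions} were known to be attained. Stallard \cite{Sta00} realised every Hausdorff dimension in $(1,2)$. Hyperbolic entire functions with $\hypdim(f)=2$ were found in \cite{Rem14}, and DeZotti and Rempe-Gillen \cite{DR20} produced many more using Poincar\'e functions. At the other end, Bergweiler \cite{Ber12a} showed that the points of $J(f)$ with bounded orbit can form a set of arbitrarily small dimension. Our main result, which contains Theorem~\ref{thm:one}, fills the whole region. We write $I(f)$ for the set of points whose orbits tend to infinity.

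\begin{thm}[All pairs of dimensions occur]\label{thm:main}
Let $0<h\le H$ and $1\le H\le2$. Then there is a transcendental entire function $f$ with
\[
 \hypdim(f)=\dim\bigl(J(f)\setminus I(f)\bigr)=h\qquad\text{and}\qquad \dim J(f)=H.
\]
The Julia set of $f$ is connected, and every Fatou component is a bounded, simply connected wandering domain.
\end{thm}

\subsection*{Eventual hyperbolic dimension}
The \emph{eventual hyperbolic dimension} $\evhypdim(f)$, introduced in \cite{DR20}, is the limit as $R\to\infty$ of the supremum of the dimensions of hyperbolic sets lying in $\{|z|\ge R\}$. It is at least one in the class $\classb$. The functions constructed for Theorem~\ref{thm:main} have $\evhypdim(f)=h$. A simpler version of the construction shows that connectivity does not even make this quantity positive.

\begin{thm}[Vanishing eventual hyperbolic dimension]\label{thm:eventual}
For every $H\in[1,2]$ there is a transcendental entire function $f$ with connected Julia set such that $\dim J(f)=H$ and $\evhypdim(f)=0$.
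\end{thm}

\subsection*{The method and its origins}
We fix a network $\Gamma$ made up of a ray and a sequence of circles, whose dimension at large scales is $H$. Away from $\Gamma$, our function is close to very large locally constant values that also lie far from $\Gamma$. This confines the Julia set to a bounded neighbourhood of the network.

Near $\Gamma$ we have no model for $f$, only the growth bound $\log|f(z)|\le e^{C|z|}$. It lets us treat $f$ near $z$ as a polynomial of degree $e^{C|z|}$. The key step is to add a random perturbation after which $|f'(z)|\ge e^{|z|^2}$ whenever $f(z)$ is near $\Gamma$. The expansion then outweighs every power of the degree, and simple counting bounds both dimensions. Matching lower bounds come from explicit pieces inserted along the circles.

Producing wandering domains by approximation goes back to Eremenko and Lyubich \cite{EL87}. H\"ormander's theorem was used for this purpose, with control of growth, by Evdoridou, Gl\"ucksam and Pardo-Sim\'on \cite{EGP23}. The perturbation argument is a form of Yomdin's quantitative Sard theory \cite{Yom83}. That a channel of bounded width leads to an escaping set of dimension one is an idea of Rempe and Stallard \cite{RS10}.

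We do not know whether a function as in Theorem~\ref{thm:one} can have finite order, or an unbounded Fatou component, or no wandering domains.

\section{Notation and preliminaries}

We write $D(z,r)$ for the open Euclidean disc, $\D=D(0,1)$ and $P_c(w)=w^2+c$. The letter $C$ denotes positive constants that may change from line to line. They are independent of all choices made in the construction, unless a subscript indicates otherwise.

\subsection*{Two analytic tools}

\begin{thm}[H\"ormander {\cite[Theorem~4.4.2]{Hor90}}]\label{thm:hormander}
Let $u$ be subharmonic on $\C$, and let $g$ be measurable with $\int|g|^2e^{-u}<\infty$. Then there is $v\in L^2_{\mathrm{loc}}(\C)$ with $\bar\partial v=g$ and
\[
 \int_\C |v|^2e^{-u}(1+|z|^2)^{-2}\le\int_\C|g|^2e^{-u}.
\]
\end{thm}

\begin{thm}[Wongkew \cite{Won93}]\label{thm:wongkew}
Let $Z\subset\R^4=\C^2$ be the zero set of a non-zero real polynomial of degree at most $d$, where $d\ge1$. For every $\eps>0$, the points of $\D^2$ within distance $\eps$ of $Z$ form a set of volume at most $Cd^4\eps$.
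\end{thm}

\subsection*{Connectivity of Fatou components}

\begin{thm}[Multiply connected components and connected Julia sets]\label{thm:topology}
Let $f$ be a transcendental entire function.
\begin{enumerate}
\item[(a)] \cite[Theorem~1.2]{BRS13} If $U$ is a multiply connected Fatou component and $\Delta\subset U$ is a disc, then for all large $n$ the set $f^n(\Delta)$ contains a round annulus centred at $0$, whose inner radius tends to infinity with $n$.
\item[(b)] \cite{Kis98} If all Fatou components are bounded and simply connected, then $J(f)$ is connected.
\end{enumerate}
\end{thm}

\subsection*{Quadratic Cantor sets}
The following standard fact is proved in Appendix~\ref{app:cantor}.

\begin{lem}[Stable Cantor repellers]\label{lem:cantor}
Let $0<d<h\le2$. There are a parameter $c$ outside the Mandelbrot set and constants $R\ge100(1+|c|)$, $\eta>0$ and $B>0$ such that every holomorphic $\phi\colon D(0,R)\to\C$ with $|\phi-P_c|\le\eta$ has the following properties.
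\begin{enumerate}
\item[(a)] The points whose $\phi$-orbits remain in $D(0,R)$ form a hyperbolic set, with dimension strictly between $d$ and $h$.
\item[(b)] Let $|w|\le R$ and $0<\rho\le1$. If $D(w,\rho)$ contains no critical value of an iterate of $\phi$, then
\[
 \sum_{m\ge0}\ \sum_{\phi^m(x)=w}|(\phi^m)'(x)|^{-h}\le B\rho^{-h}.
\]
\end{enumerate}
\end{lem}

\section{Near-critical values of polynomials}

This section contains two estimates in which the degree enters only polynomially.

\begin{lem}[Covering the near-critical values]\label{lem:sard}
Let $P$ be a polynomial of degree at most $N$, where $N\ge2$. Let $\Delta$ be a closed disc of radius at most $1$, and let $\Lambda>0$. Then $P(\{z\in\Delta\colon|P'(z)|\le\Lambda\})$ can be covered by $3N$ discs of radius $CN\Lambda$.
\end{lem}

\begin{proof}
We may assume that $P'$ is not constant. Put $A=\{z\in\Delta\colon|P'(z)|\le\Lambda\}$. A component of $A$ that does not meet $\partial\Delta$ contains a zero of $P'$. The set $A\cap\partial\Delta$ has at most $2N$ components, since $|P'|^2$ is a trigonometric polynomial of degree less than $N$ on this circle. So $A$ has at most $3N$ components.

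The curve $\{|P'|=\Lambda\}$ meets every line in at most $2N$ points. By Crofton's formula, $\partial A$ therefore has length at most $CN$. Each component $A'$ of $A$ has connected complement by the maximum principle, and hence connected boundary. Thus $P(\partial A')$ is a connected set of length at most $CN\Lambda$. Its convex hull contains $P(A')$.
\end{proof}

\begin{lem}[Moving near-critical values off a circle]\label{lem:avoid}
Let $P,Q$ be polynomials of degree at most $N$, where $N\ge2$. Let $\gamma$ be a line or a circle, and let $q,M>0$. For $\xi=(\xi^0,\xi^1)\in\C^2$ put $P_\xi(z)=P(z)+(\xi^0+\xi^1z)Q(z)$. Call $\xi$ \emph{bad} if there is a point $z$ with
\[
 |z|\le N,\qquad |Q(z)|\ge q,\qquad |Q'(z)|\le N|Q(z)|,
\]
at which $\dist(P_\xi(z),\gamma)\le M$ and $|P_\xi'(z)|\le M$. Then the bad parameters in $\D^2$ have volume at most $CN^{14}M/q$.
\end{lem}

\begin{proof}
Given $w\in\gamma$ and $z$ with $Q(z)\ne0$, there is a unique $\Xi=\Xi(z,w)\in\C^2$ such that $P_\Xi(z)=w$ and $P_\Xi'(z)=0$. It is given by
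\[
 \Xi^1=\Bigl(\frac{w-P}{Q}\Bigr)'(z),\qquad \Xi^0=\frac{w-P(z)}{Q(z)}-z\,\Xi^1 .
\]
Parametrise $\gamma$, up to one point, by a M\"obius function of a real variable $s$. The four real coordinates of $\Xi$ become quotients of real polynomials in $(\re z,\im z,s)$, of degree at most $CN$ and with a common denominator.

The real polynomials of degree at most $d$ in four variables form a space of dimension at least $d^4/24$. Substituting $\Xi$ and clearing denominators maps this space linearly into one of dimension at most $(CNd)^3$. For some $d\le CN^3$ the kernel is non-trivial. Hence all points $\Xi(z,w)$ lie in the zero set $Z$ of a non-zero polynomial of degree at most $CN^3$.

Now let $\xi$ be bad, with $z$ as in the definition, and let $w\in\gamma$ be closest to $P_\xi(z)$. Write $P_\xi-P_{\Xi(z,w)}=\ell Q$, where $\ell$ is affine. Both $\ell Q$ and its derivative have modulus at most $M$ at $z$. So $|\ell(z)|\le M/q$ and $|\ell'|\le(N+1)M/q$. It follows that $\dist(\xi,Z)\le CN^2M/q$, and Theorem~\ref{thm:wongkew} gives the claim.
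\end{proof}

\section{Construction of the function}\label{sec:construction}

Fix $h$ and $H$ as in Theorem~\ref{thm:main}. Let $k_0$ be an integer, which we take to be sufficiently large in terms of $h$ and $H$ without further mention. Put
\[
 r_0=2^{k_0}\qquad\text{and}\qquad \br{z}=\max\{|z|,r_0\}.
\]

\subsection*{The network}
For $k\ge k_0$ let
\[
 m_k=\bigl\lceil 2^{(H-1)k-\sqrt k}\,\bigr\rceil,\qquad
 \mathcal R_k=\{2^k(1+i/m_k)\colon 0\le i<m_k\},\qquad \mathcal R=\bigcup_{k\ge k_0}\mathcal R_k .
\]
Note that $m_k=1$ when $H=1$. Define the network and its neighbourhood by
\[
 \Gamma=[r_0,\infty)\cup\bigcup_{\rho\in\mathcal R}\{|z|=\rho\},\qquad T=\{z\colon\dist(z,\Gamma)\le10\}.
\]
The gap following an element of $\mathcal R_k$ has length $2^k/m_k\ge2^{\sqrt k-1}$. In particular, $T$ contains no disc of radius $100$. A \emph{vertex} is a point of $\frac1{100}(\Z+i\Z)$ within distance $11$ of $\Gamma$.

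\begin{lem}[Size of the network]\label{lem:count}
A disc of radius $r\ge2$ meets at most $Cr\,2^{-\sqrt{\log_2r}}$ of the circles of $\Gamma$, and contains at most $Cr^H\log r$ vertices.
\end{lem}

\begin{proof}
We have $m_k\le2\min\{2^{k-\sqrt k},2^{(H-1)k}\}$. Sum this bound over all $k$ with $2^k\le r$. The remaining circles are separated by gaps of length at least $\frac12\max\{2^{\sqrt{\log_2r}},r^{2-H}\}$. So the disc meets at most $C\min\{r\,2^{-\sqrt{\log_2r}},\,r^{H-1}\log r\}$ circles. The same holds for a disc of radius $r+11$, and each circle, as well as the ray, accounts for at most $Cr$ vertices.
\end{proof}

The values of our function away from the network will be close to the points
\[
 a_k=-2^{l(k)}\Bigl(1+\frac1{2m_{l(k)}}\Bigr),\qquad\text{where }l(k)=2^{11k}.
\]
The point $a_k$ lies halfway between two consecutive circles. Thus
\begin{equation}\label{eq:ak}
 2^{2^{11k}}\le|a_k|\le2^{2^{11k}+1}\qquad\text{and}\qquad \log_2\dist(a_k,\Gamma)\ge2^{11k/2}-2 .
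\end{equation}

\subsection*{The model}
We first prepare a sequence of small copies of quadratic polynomials. For $j\ge1$, let $c_j,R_j,\eta_j,B_j$ be given by Lemma~\ref{lem:cantor} for $d=hj/(j+1)$. Choose integers $k_0<k_1<k_2<\cdots$, with $k_j$ sufficiently large in terms of these four numbers. The requirements on $k_j$ are \eqref{eq:delta} below and those in the proof of Lemma~\ref{lem:site}. We call the points $z_j=-2^{k_j}\in\Gamma$ \emph{sites}.

For fixed $j$, write $a=a_{k_j}$ and $w_i=P_{c_j}^i(0)$. Let $n=n(j)$ be minimal with $|w_n|\ge|a|^2$, and set
\[
 \delta_j=(a-z_j)/w_{n+1}.
\]
If $k_j$ is large, then $|a|^2\le|w_n|\le2|a|^4$, and
\begin{equation}\label{eq:delta}
 |a|^{-8}\le|\delta_j|\le2|a|^{-3},\qquad |\delta_jw_i|\le2/|a|\quad(0\le i\le n).
\end{equation}

Now consider the set of \emph{walls}
\[
 \Sigma=[r_0-5,\infty)\cup\bigcup_{\rho\in\mathcal R}\{|z|=\rho\pm5\}.
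\]
We assign a polynomial $g_U$ to each component $U$ of $\C\setminus\Sigma$, as follows.
\begin{enumerate}
\item[(i)] If $U$ is the central disc, then $g_U=a_{k_0}$. If $U$ is the slit annulus lying between the circle of radius $\rho\in\mathcal R_k$ and the next circle of $\Gamma$, then $g_U=a_k$.
\item[(ii)] If $U=\{\,\bigl||z|-\rho\bigr|<5\}\setminus[0,\infty)$, where $\rho\in\mathcal R_k$, and $U$ contains no site, then
\[
 g_U(z)=2^{l(k)+5}\bigl((z/\rho)^{2^k}-1\bigr).
\]
\item[(iii)] If $U$ contains the site $z_j$, then
\[
 g_U(z)=z_j+\delta_jP_{c_j}\bigl((z-z_j)/\delta_j\bigr).
\]
\end{enumerate}
In all cases, $|g_U(z)|\le\exp(C\br z^{11})$ on $U$. Components of type (i) will give the Fatou set. Type (ii) gives the lower bound for the Hausdorff dimension, and type (iii) the lower bound for the hyperbolic dimension.

All errors will be multiples of
\[
 W(z)=\prod_{j\ge1}(1-z/z_j)^2,
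\]
so that they vanish to second order at the sites. Clearly $|W(z)|\le e^{|z|}$. If $z$ has distance at least $1/200$ from the sites, then also
\begin{equation}\label{eq:W}
 |W(z)|\ge \br z^{-4}/C\qquad\text{and}\qquad|W'(z)/W(z)|\le C\br z .
\end{equation}
For the first bound, note that the factors with $|z_j|\le|z|/2$ have modulus at least one, that those with $|z_j|\ge2|z|$ have product bounded away from zero, and that at most two factors remain.

\subsection*{Approximation}

\begin{prop}[An entire function close to the model]\label{prop:approx}
There is an entire function $F$ with $\log|F(z)|\le e^{C\br z}$ such that, for every component $U$ of $\C\setminus\Sigma$,
\[
 |F(z)-g_U(z)|\le C\br z^2|W(z)|\qquad\text{whenever $z\in U$ and }\dist(z,\Sigma)\ge3 .
\]
\end{prop}

\begin{proof}
We begin with a subharmonic weight that lives near the walls. Let
\[
 u_0(z)=\max\{0,\ \re e^{10z}-e^{10(r_0-6)}\}\quad\text{for }|\im z|<\pi/20,
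\]
and $u_0=0$ elsewhere. This function is subharmonic. For each radius $\sigma$ of a circle in $\Sigma$, write $\log(-z/\sigma)=x+i\theta$ with $|\theta|\le\pi$, and let
\[
 u_\sigma(z)=e^{2\sigma}\cos(2\sigma x)\cosh(2\sigma\theta)\quad\text{for }|x|<\pi/(4\sigma),
\]
and $u_\sigma=0$ elsewhere. Then $u_\sigma$ is continuous, and subharmonic outside the real segment $[\sigma-0.8,\sigma+0.8]$. On this segment,
\[
 u_0\ge e^{10\sigma}(e^{-8}-e^{-10})>e^{9\sigma}\ge u_\sigma .
\]
Hence $u=\max\{u_0,\sup_\sigma u_\sigma\}$ is subharmonic on $\C$. From the formulae we read off that $u(z)\le e^{11|z|}$ everywhere, that $u(z)=0$ if $\dist(z,\Sigma)\ge2$, and that $u(z)\ge e^{|z|}$ if $\dist(z,\Sigma)\le1/20$.

Define $\Phi(z)=\min\{1,20\dist(z,\Sigma)\}\,g_U(z)$ on each $U$, and $\Phi=0$ on $\Sigma$. This function is locally Lipschitz, and $\bar\partial\Phi$ is supported within distance $1/20$ of $\Sigma$. By \eqref{eq:W},
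\[
 \int|\bar\partial\Phi/W|^2e^{-u}\le\int_{|z|\ge r_0-6}\exp\bigl(C|z|^{11}-e^{|z|}\bigr)\le1 .
\]
Let $v$ be the solution of $\bar\partial v=\bar\partial\Phi/W$ given by Theorem~\ref{thm:hormander}. By Weyl's lemma, $F=\Phi-Wv$ is entire. The growth bound follows from the mean value inequality for $|F|^2$ on discs of radius one. If $\dist(z,\Sigma)\ge3$, then $v$ is holomorphic and $u$ vanishes on $D(z,1)$. So the mean value inequality for $|v|^2$ gives $|v(z)|\le C\br z^2$.
\end{proof}

\subsection*{Perturbation}
For $k\ge k_0$ put $n_k=2^{5k}$ and $q_k(z)=W(z)\,(z/2^{k-2})^{n_k}$. Given a sequence of parameters $\xi_k=(\xi_k^0,\xi_k^1)\in\D^2$, define
\begin{equation}\label{eq:f}
 f(z)=F(z)+\sum_{k\ge k_0}(\xi_k^0+\xi_k^1z)\,q_k(z).
\end{equation}
If $2^k\ge8\br z$, then $|z/2^{k-2}|^{n_k}\le2^{-n_k}$. For all other $k$, this quantity is at most $\exp(C\br z^5)$, because $x^5\log(4/x)$ is bounded for $0<x\le8$. So $f$ is entire, and the following hold uniformly in the parameters:
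\begin{gather}
 \log|f(z)|\le e^{C\br z}\quad\text{for all }z,\label{eq:growth}\\
 |f(z)-g_U(z)|\le|W(z)|\exp(C\br z^5)\quad\text{if $z\in U$ and }\dist(z,\Sigma)\ge3.\label{eq:error}
\end{gather}

By Cauchy's estimates, there is a function $N(r)=\lceil e^{Cr}\rceil$ with the following property. Suppose that an entire function satisfies \eqref{eq:growth}, and let $r\ge r_0/2$. Then its Taylor polynomial of degree $N(r)$ approximates it, and its derivative, to within $e^{-r}$ on $D(0,r)$. We call this polynomial the \emph{truncation at radius $r$}.

\begin{prop}[Expansion over the network]\label{prop:expansion}
The parameters in \eqref{eq:f} can be chosen so that the following holds. If $|z|\ge r_0/2$ and $z$ has distance at least $1/100$ from the sites, then
\begin{equation}\label{eq:expansion}
 \dist(f(z),\Gamma)\le e^{|z|^2}\quad\Longrightarrow\quad|f'(z)|\ge e^{|z|^2}.
\end{equation}
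\end{prop}

\begin{proof}
Choose the $\xi_k$ independently and uniformly in $\D^2$. Fix $k\ge k_0$. The points $z$ under consideration with $2^{k-1}\le|z|\le2^k$ can be covered by $C\,2^{12k}$ closed discs of radius $1/n_k$ centred at such points. Let $\Delta$ be one of these discs. We fix all parameters except $\xi=\xi_k$, and estimate the probability that \eqref{eq:expansion} fails at a point of $\Delta$ with $|z|\le2^k$.

Let $N=N(2^{k+1})$. Let $P$ be the truncation at radius $2^{k+1}$ of the function \eqref{eq:f} with $\xi_k=0$, and let $Q$ be the truncation of $q_k$. By \eqref{eq:W}, we have $|q_k|\ge2^{n_k/2}$ and $|q_k'/q_k|\le n_k$ on $\Delta$. So, with $q=\frac12\min_\Delta|q_k|$,
\[
 q\le|Q|\le Cq\quad\text{and}\quad|Q'|\le N|Q|\quad\text{on }\Delta,\qquad\log_2q\ge2^{5k-2}.
\]
Set $M=\exp(4^k)+1\le q$, and define $P_\xi$ as in Lemma~\ref{lem:avoid}. If \eqref{eq:expansion} fails at $z\in\Delta$ with $|z|\le2^k$, then
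\[
 \dist(P_\xi(z),\Gamma)\le M\qquad\text{and}\qquad|P_\xi'(z)|\le M .
\]
In this case $|P'(z)|\le CN^2q$ and $|P_\xi(z)-P(z)|\le CNq$. By Lemma~\ref{lem:sard}, a point of $\Gamma$ closest to $P_\xi(z)$ lies in one of $3N$ discs of radius $CN^3q$, and these discs do not depend on $\xi$. By Lemma~\ref{lem:count}, that point belongs to one of at most
\[
 CN^4q\,2^{-\sqrt{\log_2q}}
\]
fixed circles and lines. Applying Lemma~\ref{lem:avoid} to each of them, we bound the probability of failure by
\[
 CN^{18}M\,2^{-\sqrt{\log_2q}}\le\exp(C4^k)\cdot2^{-2^{5k/2-1}} .
\]
The sum of these bounds over all $\Delta$ and all $k\ge k_0$ is less than one.
\end{proof}

From now on, $f$ denotes a function \eqref{eq:f} given by Proposition~\ref{prop:expansion}.

\subsection*{Inverse branches}

\begin{lem}[Branches away from the sites]\label{lem:branch}
Let $|z|\ge r_0-11$, and suppose that $z$ has distance at least $1/50$ from the sites. Put $\rho=e^{|z|^2/2}$. If $\dist(f(z),\Gamma)\le\rho$, then there is a branch
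\[
 \psi\colon D(f(z),2\rho)\to D(z,1/100)
\]
of $f^{-1}$ with $\psi(f(z))=z$ and $|\psi'|\le e^{-(|z|-1)^2}$.
\end{lem}

\begin{proof}
Let $\zeta\in D(z,1/100)$ with $f(\zeta)\in D(f(z),2\rho)$. Then $\dist(f(\zeta),\Gamma)\le3\rho\le e^{|\zeta|^2}$, so $|f'(\zeta)|\ge e^{(|z|-1)^2}$ by \eqref{eq:expansion}. Lift a radius of $D(f(z),2\rho)$, starting at $z$. While the lift stays in $D(z,1/100)$, its length is at most $2\rho e^{-(|z|-1)^2}<1/200$. Hence it never leaves this disc and never meets a critical point. So the local inverse continues along every radius.
\end{proof}

Next we describe $f$ near a site $z_j$. Write $k=k_j$, $a=a_k$, $c=c_j$ and $\delta=\delta_j$. In the coordinate $w=(z-z_j)/\delta$, the map $f$ becomes
\begin{equation}\label{eq:phi}
 \phi(w)=w^2(1+\beta(w))+c,\qquad|\beta(w)|\le|a|^{-2}\quad\text{for }|w|<2/|\delta|,
\end{equation}
with $\beta$ holomorphic. Indeed, \eqref{eq:error} gives $|f(z)-g_U(z)|\le|z-z_j|^2\exp(C2^{5k})$ on $D(z_j,2)$, and $|\delta|\exp(C2^{5k})\le|a|^{-2}$ by \eqref{eq:ak} and \eqref{eq:delta}. Let
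\[
 V_j=D\bigl(z_j,1.5/|\delta|\bigr),\qquad V_j'=D(z_j,1.3)\cap f^{-1}(V_j),\qquad f_j=f|_{V_j'} .
\]
By Rouch\'e's theorem, $f_j\colon V_j'\to V_j$ is proper of degree two, and its only critical point is $z_j$. Also $f(D(z_j,1))\subset D(z_j,1.1/|\delta|)$, so $D(z_j,1)\subset V_j'$.

\begin{lem}[Branches near a site]\label{lem:site}
The following hold.
\begin{enumerate}
\item[(a)] The points whose orbits remain in $D(z_j,1)$ form a hyperbolic set $Y_j$, with $hj/(j+1)<\dim Y_j<h$.
\item[(b)] Let $y$ be a vertex with $0.9\le|y-z_j|\le1.2/|\delta_j|$. Then all inverse branches $\psi$ of all iterates $f_j^m$, $m\ge1$, are defined on $D(y,0.4)$, and
\[
 \sum_\psi|\psi'(y)|^h\le2^{12k_j}\max\{|a_{k_j}|,|y-z_j|\}^{-h}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We drop the index $j$ from $R_j,\eta_j,B_j$. For large $k$, \eqref{eq:phi} shows that $\phi$ satisfies the hypothesis of Lemma~\ref{lem:cantor}. Moreover, $|\phi(w)|\ge2|w|$ when $R\le|w|<2/|\delta|$. This proves (a).

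For (b), we first locate the critical orbit. Recall that $w_i=P_c^i(0)$ and $n=n(j)$. Let $e_i=|\phi^i(0)/w_i-1|$, so that $e_1=0$. Since $w_i^2/w_{i+1}$ is bounded in terms of $c$, we have
\[
 e_{i+1}\le C_c\,(e_i+|a|^{-2})\qquad\text{as long as $e_i\le1$ and $i\le n$}.
\]
The sequence $w_i$ grows doubly exponentially, so $n\le C_c+\log_2\log|a|$. For large $k$ it follows that $e_i\le|a|^{-3/2}$ for all $i\le n+1$. By \eqref{eq:delta} and the definition of $\delta$,
\[
 f^i(z_j)\in D(z_j,1/2)\quad(0\le i\le n),\qquad f^{n+1}(z_j)\in D(a,1).
\]
The last point lies outside $V_j'$ and far from $\Gamma$. So $D(y,0.4)\subset V_j$ contains no critical value of an iterate of $f_j$, and all branches are defined on this disc.

Put $\Lambda=\max\{|a|,|y-z_j|\}$ and $y'=(y-z_j)/\delta$. Then $|\delta|\le1.2/\Lambda$ and $|y'|\ge\Lambda^2/1.2$. In the coordinate $w$, consider a point $w$ with $|w|\ge R$. Its two preimages $x$ satisfy
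\[
 |x|\le2|w|^{1/2}\qquad\text{and}\qquad|\phi'(x)|\ge1.8\,|w|^{1/2}.
\]
Follow each backward orbit of $y'$ until it first enters $\overline{D(0,R)}$. The first inequality shows that this happens after $i$ steps with $2^i\le C\log|y'|\le C2^{11k}$. Hence we meet at most $C2^{11k}$ iterated preimages in all. By the second inequality, the corresponding iterate has derivative at least $\Lambda$ at each of them.

Let $w$ be a point of first entry, with $\phi^i(w)=y'$. By Koebe's theorem, the pullback of $D(y',0.4/|\delta|)$ around $w$ contains $D(w,\rho)$, where
\[
 \rho=\min\bigl\{1,\ (10|\delta|\,|(\phi^i)'(w)|)^{-1}\bigr\}.
\]
This pullback avoids the critical orbit. By Lemma~\ref{lem:cantor}(b), the point $w$ and all its iterated preimages together contribute at most
\[
 B\rho^{-h}|(\phi^i)'(w)|^{-h}\le B\bigl(\Lambda^{-h}+(10|\delta|)^h\bigr)\le CB\Lambda^{-h}.
\]
The whole sum is thus at most $C(1+B)2^{11k}\Lambda^{-h}$. For large $k$ this is at most $2^{12k}\Lambda^{-h}$.
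\end{proof}

\section{Upper bounds}\label{sec:upper}

Let $z\notin T$, and choose $k$ with $2^k\le\br z<2^{k+1}$. Then $z$ lies in a component of type (i), at distance more than $3$ from $\Sigma$. So $|f(z)-a_k|\le\exp(C2^{5k})$ by \eqref{eq:error}. Comparing with \eqref{eq:ak}, we obtain
\begin{equation}\label{eq:outside}
 f(z)\notin T\qquad\text{and}\qquad 2^{2^{11k}-1}\le|f(z)|\le\exp(\br z^{11}).
\end{equation}
In particular, $f$ is transcendental, and the iterates tend to infinity uniformly on $\C\setminus T$. Therefore
\[
 J(f)\subset X:=\{z\colon f^n(z)\in T\text{ for all }n\ge0\}.
\]
We now bound the dimension of $X$.

\subsection*{A coding by vertices}
Let $X_0\subset X$ consist of the points that are eventually mapped into one of the sets $Y_j$. It is a countable union of sets of dimension less than $h$.

Define $\hat f\colon X\setminus X_0\to X\setminus X_0$ as follows. If $z$ lies in none of the discs $D(z_j,1)$, then $\hat f(z)=f(z)$. If $z\in D(z_j,1)$, then $\hat f(z)$ is the first point of the orbit of $z$ outside this disc. For $z\in T$, let $p(z)$ be a vertex closest to $z$, so that $|p(z)-z|<1/100$.

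Let $z\in X\setminus X_0$, and write $p=p(z)$ and $p'=p(\hat f(z))$. By Lemmas~\ref{lem:branch} and~\ref{lem:site}, the inverse branch of the relevant iterate that takes $\hat f(z)$ to $z$ is defined on $D(p',0.4)$. We call each branch $\psi$ arising in this way an \emph{edge} from $p$ to $p'$, and write $\psi\colon p\to p'$. It is a \emph{site edge} if $z$ lies in some $D(z_j,1)$, and an \emph{ordinary edge} otherwise. Its weight is
\[
 \|\psi\|=\sup_{D(p',0.1)}|\psi'|\le C|\psi'(p')|,
\]
where the inequality follows from Koebe's theorem.

\begin{lem}[Sums over edges]\label{lem:edges}
The following hold.
\begin{enumerate}
\item[(a)] For all vertices $p$ and $p'$, we have $\displaystyle\sum_{\psi\colon p\to p'}\|\psi\|^h\le e^{-2|p|}$.
\item[(b)] For every $t>H$, we have $\displaystyle\sum_{p'}\sum_{\psi\colon p\to p'}\|\psi\|^t\to0$ as $p\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
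We treat ordinary edges first. Let $P$ be the truncation of $f$ at radius $|p|+2$, and let $N=N(|p|+2)$. Distinct ordinary edges from $p$ to $p'$ map $D(p',0.4)$ onto disjoint subsets of $D(p,1)$. By Rouch\'e's theorem, each of these subsets contains a simple zero of $P-p'$. So there are at most $N$ such edges. By Lemma~\ref{lem:branch}, each has weight at most $1/\Lambda_0$, where $\Lambda_0=e^{(|p|-2)^2}$. Since $|p|\ge r_0-11$,
\begin{equation}\label{eq:ordinary}
 N\Lambda_0^{-h}\le\tfrac12e^{-2|p|}.
\end{equation}

Now let $\Lambda=2^i\Lambda_0$ with $i\ge0$, and consider an ordinary edge $\psi\colon p\to p'$ with $1/(2\Lambda)<\|\psi\|\le1/\Lambda$. At the point $z=\psi(p')\in D(p,1)$ we have $|P'(z)|\le C\Lambda$ and $|P(z)-p'|\le1$. By Lemma~\ref{lem:sard}, $p'$ lies in one of $3N$ discs of radius $CN\Lambda$, which depend only on $p$ and $\Lambda$. By Lemma~\ref{lem:count}, there are at most $CN(N\Lambda)^H\log(N\Lambda)$ possibilities for $p'$. The contribution of ordinary edges to (b) is therefore at most
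\[
 \sum_{i\ge0}CN^4(2^i\Lambda_0)^{H-t}\log(2^iN\Lambda_0)\le C_tN^5\Lambda_0^{-(t-H)/2},
\]
which tends to zero as $p\to\infty$.

Site edges start only at vertices $p$ with $|p-z_j|\le2$ for some $j$. Write $k=k_j$. By Lemma~\ref{lem:site}(b), their contribution to (a) is at most $C2^{12k}|a_k|^{-h}\le\frac12e^{-2|p|}$. Together with \eqref{eq:ordinary}, this proves (a). Finally, let $t>H$, so that $t\ge h$. By Lemmas~\ref{lem:site}(b) and~\ref{lem:count}, the contribution of site edges to (b) is at most
\[
 (C2^{12k})^{t/h}\sum_{p'}\max\{|a_k|,|p'-z_j|\}^{-t}\le C_t\,(C2^{12k})^{t/h}\,|a_k|^{-(t-H)/2}.
\]
This tends to zero as $k\to\infty$.
\end{proof}

By (a), every edge has weight less than $10^{-3}$. So an edge $\psi\colon p\to p'$ maps $D(p',0.1)$ into $D(p,0.1)$. To a path of edges $\psi_i\colon p_{i-1}\to p_i$, $1\le i\le n$, we associate the \emph{piece}
\begin{equation}\label{eq:piece}
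 \psi_1\circ\dots\circ\psi_n\bigl(D(p_n,0.1)\bigr).
\end{equation}
Its diameter is at most $\prod_i\|\psi_i\|$. Each $z\in X\setminus X_0$ determines an infinite path, with $p_n=p(\hat f^n(z))$, and belongs to the pieces of all its initial segments.

\begin{prop}[Upper bounds for the dimensions]\label{prop:upper}
We have $\dim(X\setminus I(f))\le h$ and $\dim X\le H$.
\end{prop}

\begin{proof}
All vertices have modulus at least $r_0-11$, so $\sum_{p'}e^{-|p'|}\le1$. By Lemma~\ref{lem:edges}(a),
\[
 \sum_{p'}\sum_{\psi\colon p\to p'}\|\psi\|^he^{-|p'|}\le\tfrac12e^{-|p|}.
\]
Fix $p_0$ and $R>0$. By induction, the sum of $\prod_i\|\psi_i\|^h$ over all paths of length $n$ from $p_0$ with $|p_n|\le R$ is at most $2^{-n}e^R$. This is summable in $n$. Hence the points of $X\setminus X_0$ whose path visits $D(0,R)$ infinitely often form a set of zero $h$-dimensional Hausdorff measure.

For the remaining points of $X\setminus X_0$ we have $p_n\to\infty$. These points belong to $I(f)$, since the iterates skipped by $\hat f$ stay in the disc $D(z_j,1)$ in which the step begins. As $\dim X_0\le h$, the first claim follows.

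Let $t>H$, and choose $R$ such that the sum in Lemma~\ref{lem:edges}(b) is at most $1/2$ for $|p|\ge R$. The sum of $\prod_i\|\psi_i\|^t$ over all paths of length $n$ from $p_0$ that avoid $D(0,R)$ is then at most $2^{-n}$. So the points whose path avoids $D(0,R)$ form a set of dimension at most $t$. Every point with $p_n\to\infty$ is mapped into this set by an iterate of $f$. Taking preimages under non-constant holomorphic maps does not increase dimension. Since $h\le H<t$, we conclude that $\dim X\le t$.
\end{proof}

\section{Connectivity of the Julia set}

\begin{prop}[Fatou components]\label{prop:fatou}
Every Fatou component of $f$ is a bounded, simply connected wandering domain. In particular, $J(f)$ is connected.
\end{prop}

\begin{proof}
\emph{Step 1: $X$ has empty interior.} The set $X_0$ has zero area. If $X$ had interior, then it would contain a neighbourhood of a point of $X\setminus X_0$, and hence a piece \eqref{eq:piece}. By forward invariance, $D(p_n,0.1)\subset X$. Choose $z\in D(p_n,0.05)$ at distance at least $1/50$ from the sites. By Lemma~\ref{lem:branch}, $f(D(z,1/100))$ contains a disc of radius $100$. This is impossible, since $f(X)\subset T$.

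So every Fatou component $U$ contains a disc $\Delta$ that is eventually mapped into $\C\setminus T$, where it stays by \eqref{eq:outside}. In particular, $f^n\to\infty$ locally uniformly on $U$.

\smallskip
\emph{Step 2: $U$ is simply connected.} The set $T$ contains $[r_0,\infty)$. For large $n$, the set $f^n(\Delta)$ therefore contains no large circle centred at $0$. Now apply Theorem~\ref{thm:topology}(a).

\smallskip
\emph{Step 3: growth along curves.} Let $\gamma$ be a compact curve of diameter at least $1$, with $s=\max_\gamma|z|\ge2r_0^2$. We claim that
\begin{equation}\label{eq:curves}
 \max_\gamma|f|\ge e^{s^2/4}.
\end{equation}
Choose $z\in\gamma$ with $|z|\ge s-1$, at distance at least $1/50$ from the sites, and put $\rho=e^{|z|^2/2}$. If \eqref{eq:curves} fails, then $f(\gamma)\subset D(0,\rho/2)\subset D(f(z),\rho)$, and $\dist(f(z),\Gamma)\le\rho$. By Lemma~\ref{lem:branch}, the component of $f^{-1}(D(f(z),\rho))$ containing $z$ lies in $D(z,1/100)$. This component contains $\gamma$, which is a contradiction.

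\smallskip
\emph{Step 4: $U$ is bounded.} By \eqref{eq:curves}, $f$ maps unbounded domains to unbounded domains. By Step~1, we may therefore assume that $U$ contains a point $\zeta\notin T$. Suppose that $U$ is unbounded, and let $\gamma\subset U$ be a curve from $\zeta$ to a point of modulus at least $\br\zeta^7$. Set
\[
 \rho_n=\br{f^n(\zeta)}\qquad\text{and}\qquad s_n=\max_\gamma|f^n| .
\]
Assume that $s_n\ge\rho_n^\alpha$, where $\alpha\ge7$. Then \eqref{eq:curves}, applied to $f^n(\gamma)$, and \eqref{eq:outside} give
\[
 \log s_{n+1}\ge\rho_n^{2\alpha}/4\ge2\alpha\rho_n^{11}\ge2\alpha\log\rho_{n+1}.
\]
So $\log s_n/\log\rho_n\to\infty$. On the other hand, for large $n$ the functions $\log|f^n|$ are positive and harmonic on a fixed connected neighbourhood of $\gamma$. By Harnack's inequality, the same ratio is bounded. This contradiction shows that $U$ is bounded.

\smallskip
Since all Fatou components are bounded and their points escape, none is periodic or preperiodic. The Julia set is connected by Theorem~\ref{thm:topology}(b).
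\end{proof}

\section{A lower bound}

\begin{prop}[Lower bound for the Hausdorff dimension]\label{prop:lower}
We have $\dim J(f)\ge H$.
\end{prop}

\begin{proof}
For $H=1$ this follows from Proposition~\ref{prop:fatou}. So let $H>1$; then $m_k\ge2$ for all $k\ge k_0$.

A \emph{marked point of level $k$} is a point $\zeta$ with $\re\zeta<0$ and $\zeta^{2^k}=\rho^{2^k}$, where $\rho\in\mathcal R_k$ and the circle of radius $\rho$ contains no site. There are at least $m_k2^k/8$ such points. The closed discs of radius one around marked points are pairwise disjoint.

Let $\zeta$ be a marked point of level $k$, and write $l=l(k)$. On $D(\zeta,2)$, the model function is $2^{l+5}(e^{\lambda(z)}-1)$, where
\[
 \lambda(z)=2^k\log(z/\zeta)=(2^k/\zeta)(z-\zeta)+O(2^{-k}),\qquad 1/2<|2^k/\zeta|\le1 .
\]
The model has exactly one zero in $D(\zeta,1)$, and its modulus is at least $8\cdot2^l$ on the boundary of this disc. By \eqref{eq:error} and Rouch\'e's theorem, there is a branch
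\[
 \psi_\zeta\colon D(0,6\cdot2^l)\to D(\zeta,1)
\]
of $f^{-1}$. Also $|f|\le C2^l$ on $D(\zeta,2)$. Cauchy's estimates for $f$ and for $\psi_\zeta$ now give
\[
 C^{-1}2^{-l}|x-x'|\le|\psi_\zeta(x)-\psi_\zeta(x')|\le C2^{-l}|x-x'|\qquad\text{for }x,x'\in D(0,3\cdot2^l).
\]
The disc $D(0,3\cdot2^l)$ contains the closed unit discs around all marked points of level $l$.

Put $l_0=k_0$ and $l_{n+1}=l(l_n)$, and fix a marked point $\zeta_0$ of level $l_0$. A \emph{cylinder of generation $n$} is a set
\[
 \psi_{\zeta_0}\circ\dots\circ\psi_{\zeta_{n-1}}\bigl(\overline{D(\zeta_n,1)}\bigr),
\]
where each $\zeta_i$ is a marked point of level $l_i$. Write $d_n=2^{-(l_1+\dots+l_n)}$. The cylinders of generation $n\ge1$ are pairwise disjoint. Each has diameter at most $C^nd_n$ and contains a disc of radius $C^{-n}d_n$.

Let $Z$ be the set of points that lie in a cylinder of every generation. These points escape, while each cylinder of generation $n$ contains a zero of $f^{n+1}$. So the iterates are not equicontinuous at any point of $Z$, and $Z\subset J(f)$.

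Let $\mu$ be the probability measure on $Z$ that gives equal mass to all cylinders of the same generation. Fix $s$ with $1<s<H$. For large $l$ we have $m_l\ge2^{(s-1)l}$. So a cylinder of generation $n$ has mass at most $C_s8^nd_n^s$.

Let $\Delta$ be a disc of radius $r$, where $d_{n+1}\le r<d_n$ and $n$ is large. Put $l=l_{n+1}$ and $x=r/d_{n+1}\in[1,2^l)$. By comparing areas, $\Delta$ meets at most $C^n$ cylinders of generation $n$. The part of $\Delta$ in one of them is mapped by $f^{n+1}$ to a set of diameter at most $C^nx$. Such a set meets the unit discs around at most $C^nx(1+xm_l2^{-l})$ marked points of level $l$. So the proportion of subcylinders of generation $n+1$ that meet $\Delta$ is at most
\[
 C^n\Bigl(\frac{x}{m_l2^l}+\frac{x^2}{4^l}\Bigr)\le2C^n(x/2^l)^s=2C^n(r/d_n)^s .
\]
Hence $\mu(\Delta)\le C_sC^nr^s$. Since $r<2^{-l_n}$ and $l_n/n\to\infty$, we have $C^n=r^{-o(1)}$ as $r\to0$. The mass distribution principle gives $\dim Z\ge s$, and $s<H$ was arbitrary.
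\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:one}]
Propositions~\ref{prop:upper} and~\ref{prop:lower} show that $\dim J(f)=H$. Every hyperbolic set is contained in $J(f)\setminus I(f)$. So Lemma~\ref{lem:site}(a) and Proposition~\ref{prop:upper} give
\[
 h=\sup_j\dim Y_j\le\hypdim(f)\le\dim\bigl(J(f)\setminus I(f)\bigr)\le h .
\]
Since $z_j\to\infty$, also $\evhypdim(f)=h$. The topological claims are Proposition~\ref{prop:fatou}. This proves Theorem~\ref{thm:main}, and Theorem~\ref{thm:one} is the case $H=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eventual}]
Carry out the construction with $h=1$ and without any sites, so that $W=1$, $X_0=\emptyset$ and all edges are ordinary. Propositions~\ref{prop:upper}, \ref{prop:fatou} and~\ref{prop:lower} hold with the same proofs. So $J(f)$ is connected and has dimension $H$.

Let $t>0$. There is $R>0$ such that \eqref{eq:ordinary} holds with $t$ in place of $h$ whenever $|p|\ge R$. We apply the first part of the proof of Proposition~\ref{prop:upper}, with exponent $t$, to paths that avoid $D(0,R)$. It shows that every hyperbolic set in $\{|z|\ge R+1\}$ has dimension at most $t$. Hence $\evhypdim(f)=0$.
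\end{proof}

\appendix
\section{Stable Cantor repellers}\label{app:cantor}

\begin{proof}[Proof of Lemma~\ref{lem:cantor}]
On the complement of the Mandelbrot set, which is connected, the function $c\mapsto\dim J(P_c)$ is continuous \cite{Rue82} and tends to zero as $c\to\infty$. Its supremum there is $2$. Indeed, by Shishikura \cite{Shi98} there are parameters on the boundary of the Mandelbrot set with hyperbolic dimension two, and hyperbolic sets persist under perturbation with nearly the same dimension. So we can choose $c$ outside the Mandelbrot set with $d<\dim J(P_c)<h$. Put $R=100(1+|c|)$.

The set $J(P_c)$ is a conformal expanding repeller. Part (a) is the stability of such repellers and the continuity of their dimension; see \cite{PU10}.

Since $h>\dim J(P_c)$, Bowen's formula shows that the pressure at exponent $h$ is negative. Hence there are a compact neighbourhood $Y$ of $J(P_c)$ and integers $m_0,m_1\ge1$ with the following properties. The set $Y$ avoids the critical orbit. Both $P_c^{-1}(Y)$ and $P_c^{-m_0}(\overline{D(0,R+1)})$ lie in the interior of $Y$. Finally,
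\[
 \sum_{P_c^{m_1}(x)=w}|(P_c^{m_1})'(x)|^{-h}\le1/4\qquad\text{for all }w\in Y.
\]
For small $\eta$ these properties persist for $\phi$, with $1/2$ in place of $1/4$. So the series in (b) is bounded on $Y$, uniformly in $\phi$.

Now let $w$ and $\rho$ be as in (b). All inverse branches of $\phi^m$ with $m\le m_0$ are defined on $D(w,\rho)$, and take values in $D(0,R+1)$. By Cauchy's estimate, their derivatives at $w$ are at most $(R+1)/\rho$. There are at most $2^{m_0+1}$ such branches, and those with $m=m_0$ map $w$ into $Y$. This proves (b).
\end{proof}

\begin{thebibliography}{EGP23}

\bibitem[AL22]{AL22}
A.~Avila and M.~Lyubich, \emph{Lebesgue measure of Feigenbaum Julia sets}, Ann. of Math. (2) \textbf{195} (2022), 1--88.

\bibitem[Bak75]{Bak75}
I.~N. Baker, \emph{The domains of normality of an entire function}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{1} (1975), 277--283.

\bibitem[Ber12a]{Ber12a}
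W.~Bergweiler, \emph{On the set where the iterates of an entire function are bounded}, Proc. Amer. Math. Soc. \textbf{140} (2012), 847--853.

\bibitem[Ber12b]{Ber12b}
W.~Bergweiler, \emph{On the packing dimension of the Julia set and the escaping set of an entire function}, Israel J. Math. \textbf{192} (2012), 449--472.

\bibitem[Bis18]{Bis18}
C.~J. Bishop, \emph{A transcendental Julia set of dimension 1}, Invent. Math. \textbf{212} (2018), 407--460.

\bibitem[BKZ09]{BKZ09}
K.~Bara\'nski, B.~Karpi\'nska and A.~Zdunik, \emph{Hyperbolic dimension of Julia sets of meromorphic maps with logarithmic tracts}, Int. Math. Res. Not. IMRN (2009), 615--624.

\bibitem[BL21]{BL21}
J.~Burkart and K.~Lazebnik, \emph{Transcendental Julia sets of minimal Hausdorff dimension}, preprint, 2021.

\bibitem[BRS13]{BRS13}
W.~Bergweiler, P.~J. Rippon and G.~M. Stallard, \emph{Multiply connected wandering domains of entire functions}, Proc. Lond. Math. Soc. (3) \textbf{107} (2013), 1261--1301.

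\bibitem[DR20]{DR20}
A.~DeZotti and L.~Rempe-Gillen, \emph{Eventual hyperbolic dimension of entire functions and Poincar\'e functions of polynomials}, arXiv:2001.06353, 2020.

\bibitem[EGP23]{EGP23}
V.~Evdoridou, A.~Gl\"ucksam and L.~Pardo-Sim\'on, \emph{Unbounded fast escaping wandering domains}, Adv. Math. \textbf{417} (2023).

\bibitem[EL87]{EL87}
A.~E. Eremenko and M.~Yu. Lyubich, \emph{Examples of entire functions with pathological dynamics}, J. London Math. Soc. (2) \textbf{36} (1987), 458--468.

\bibitem[GX26]{GX26}
Y.~Gao and L.~Xu, \emph{Dimension dichotomy of connected Julia sets}, arXiv:2612.05621, 2026.

\bibitem[H\"or90]{Hor90}
L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, third ed., North-Holland, Amsterdam, 1990.

\bibitem[Kis98]{Kis98}
M.~Kisaka, \emph{On the connectivity of Julia sets of transcendental entire functions}, Ergodic Theory Dynam. Systems \textbf{18} (1998), 189--205.

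\bibitem[McM87]{McM87}
C.~T. McMullen, \emph{Area and Hausdorff dimension of Julia sets of entire functions}, Trans. Amer. Math. Soc. \textbf{300} (1987), 329--342.

\bibitem[MU08]{MU08}
V.~Mayer and M.~Urba\'nski, \emph{Geometric thermodynamic formalism and real analyticity for meromorphic functions of finite order}, Ergodic Theory Dynam. Systems \textbf{28} (2008), 915--946.

\bibitem[PU10]{PU10}
F.~Przytycki and M.~Urba\'nski, \emph{Conformal fractals: ergodic theory methods}, Cambridge University Press, Cambridge, 2010.

\bibitem[Rem09]{Rem09}
L.~Rempe, \emph{Hyperbolic dimension and radial Julia sets of transcendental functions}, Proc. Amer. Math. Soc. \textbf{137} (2009), 1411--1420.

\bibitem[Rem14]{Rem14}
L.~Rempe-Gillen, \emph{Hyperbolic entire functions with full hyperbolic dimension and approximation by Eremenko--Lyubich functions}, Proc. Lond. Math. Soc. (3) \textbf{108} (2014), 1193--1225.

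\bibitem[RS10]{RS10}
L.~Rempe and G.~M. Stallard, \emph{Hausdorff dimensions of escaping sets of transcendental entire functions}, Proc. Amer. Math. Soc. \textbf{138} (2010), 1657--1665.

\bibitem[Rue82]{Rue82}
D.~Ruelle, \emph{Repellers for real analytic maps}, Ergodic Theory Dynam. Systems \textbf{2} (1982), 99--107.

\bibitem[Shi98]{Shi98}
M.~Shishikura, \emph{The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets}, Ann. of Math. (2) \textbf{147} (1998), 225--267.

\bibitem[Sta94]{Sta94}
G.~M. Stallard, \emph{The Hausdorff dimension of Julia sets of meromorphic functions}, J. London Math. Soc. (2) \textbf{49} (1994), 281--295.

\bibitem[Sta96]{Sta96}
G.~M. Stallard, \emph{The Hausdorff dimension of Julia sets of entire functions II}, Math. Proc. Cambridge Philos. Soc. \textbf{119} (1996), 513--536.

\bibitem[Sta00]{Sta00}
G.~M. Stallard, \emph{The Hausdorff dimension of Julia sets of entire functions IV}, J. London Math. Soc. (2) \textbf{61} (2000), 471--488.

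\bibitem[UZ03]{UZ03}
M.~Urba\'nski and A.~Zdunik, \emph{The finer geometry and dynamics of the hyperbolic exponential family}, Michigan Math. J. \textbf{51} (2003), 227--250.

\bibitem[Won93]{Won93}
R.~Wongkew, \emph{Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. \textbf{159} (1993), 177--184.

\bibitem[Yom83]{Yom83}
Y.~Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. \textbf{264} (1983), 495--515.

\bibitem[Zdu90]{Zdu90}
A.~Zdunik, \emph{Parabolic orbifolds and the dimension of the maximal measure for rational maps}, Invent. Math. \textbf{99} (1990), 627--649.

\end{thebibliography}

\end{document}
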